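\documentclass[reqno,11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\renewcommand{\H}{\mathcal H}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\SMT}{\mathrm{SMT}}
\newcommand{\MST}{\mathrm{MST}}
\newcommand{\Rel}{\mathrm{Rel}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Convex relaxation of functionals defined on 1-dimensional connected sets: a sharp bound in the planar case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

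\maketitle

\begin{abstract}
We study how far the convex relaxation of the Euclidean Steiner tree problem, due to Marchese--Massaccesi and Bonafini--Orlandi--Oudet, can be from the original problem. For every finite set of terminals in the plane we prove that the relaxed minimum is at least $\sqrt3/2$ times the length of a minimal spanning tree, and this constant is optimal. Hence the relaxation, although not exact, has integrality gap at most $2/\sqrt3<1.155$ for any number of terminals. The same holds for the bidirected cut relaxation of planar Euclidean instances. The calibration certifying the bound comes from a sharp Lipschitz extension theorem, which we prove by deforming the flat metric on the complement of the spanning tree. In arbitrary dimension we show that the gap is at most $\sqrt3$.
\end{abstract}

\section{Introduction}

Minimizing length among connected sets is a nonconvex problem, with many local minima corresponding to the different ways in which a network may branch. A common remedy, in geometric measure theory as well as in imaging and in combinatorial optimization, is to let the network carry flows and to minimize a convex functional of these flows. The new problem can be solved globally, and its dual provides certificates of optimality. The price is that its minimizers need no longer be networks. In this article we estimate that price in the basic case of shortest networks in the plane.

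Given a set $A=\{P_1,\dots,P_N\}\subset\R^d$ of terminals, the Steiner tree problem \cite{GiPo} is to find
$$
\SMT(A)=\inf\{\H^1(S)\,:\,S\text{ connected},\ S\supset A\}.
\leqno{(\text{STP})}
$$
The infimum is attained by a tree made of segments, whose additional vertices are triple junctions with angles of $120^\circ$. If no additional vertices are allowed we obtain a minimal spanning tree, whose length we denote by $\MST(A)$. While the latter is easy to compute, (STP) is NP-hard already for $d=2$ \cite{GaGrJo}.

Marchese and Massaccesi \cite{MaMa} wrote (STP) as a mass minimization problem for currents with coefficients in $\mathbb Z^{N-1}$. Bonafini, Orlandi and Oudet \cite{BoOrOu}, in the spirit of \cite{ChCrPo}, computed the local convex envelope $\mathcal R^0$ of this mass, recalled in \eqref{eq:R0} below. They were led to the convex problem
$$
\Rel(A)=\inf\left\{\mathcal R^0(\Lambda_1,\dots,\Lambda_{N-1})\,:\,\dv\Lambda_i=\delta_{P_i}-\delta_{P_N}\right\},
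\leqno{(\text{Rel})}
$$
whose unknowns are vector measures; see also \cite{BoOrOu2,BoOu}. They asked whether relaxed minimizers have integer weights \cite[Remark 4.4]{BoOrOu}, and showed that the relaxation loses at most a factor $N-1$ \cite[Lemma 4.5]{BoOrOu}. Exactness turned out to fail, for instance on the regular pentagon \cite{Bo}. What decides the usefulness of the method is therefore the size of the \emph{integrality gap} $\SMT(A)/\Rel(A)$.

The same question has a long history in combinatorial optimization, where the discrete form of (Rel) is known as the bidirected cut relaxation. For general graphs the classical bound $2$ on its gap was improved only recently, to $1.9988$ by Byrka, Grandoni and Traub \cite{ByGrTr} and to $1.898$ by Paschmanns and Traub \cite{PaTr}. There are graphs on which the gap approaches $6/5$ \cite{Vi}. We know of no better published upper bound for Euclidean instances.

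Our main result (Theorem \ref{thm:main}) is that every finite set $A\subset\R^2$ satisfies
\begin{equation}\label{eq:main}
\frac{\sqrt3}{2}\,\MST(A)\le\Rel(A)\le\SMT(A)\le\MST(A),
\end{equation}
where the constant $\sqrt3/2$ is optimal. In particular the gap in the plane is at most $2/\sqrt3<1.155$, which is below what can occur on general graphs. A simpler construction gives the bound $\sqrt3$ in every dimension (Proposition \ref{prop:anyd}).

If $\Rel$ is replaced by $\SMT$, the first inequality in \eqref{eq:main} becomes the one conjectured by Gilbert and Pollak \cite{GiPo}. A proof was proposed by Du and Hwang \cite{DuHw} and later found to be incomplete \cite{InKiMaSh,IvTu}; for partial results see \cite{ChGr,Ke}. We do not use the inequality for trees, which follows from \eqref{eq:main}. Conversely, it says nothing about (Rel). The competitors of (Rel) may contain cycles and diffuse parts, and they obey no $120^\circ$ rule. In Example \ref{ex:eight} the relaxed minimum equals the lower bound in \eqref{eq:main} while every tree is strictly longer.

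To control all relaxed competitors at once we construct a calibration. This amounts to extending a certain map from $A$ to the whole plane with Lipschitz constant $2/\sqrt3$ (Theorem \ref{thm:ext}). We cut along a minimal spanning tree and let the flat metric of the resulting polygon vary. The reciprocal of the best Lipschitz constant is a concave function of the squared length of a diagonal, and this reduces the problem to isosceles triangles, where the extension is explicit.

Several ingredients come from earlier work. Chakrabarty, Devanur and Vazirani \cite{ChDeVa} described the dual of the bidirected cut relaxation through Lipschitz maps into a simplex. The clusters we use are those of moat growing algorithms \cite{GoWi,ByGrTr}. The idea that extremal configurations should be triangulated by edges of minimal spanning trees is due to Du and Hwang \cite{DuHw}, who vary the edge lengths of a fixed tree rather than the ambient metric. Convexity in the squared edge lengths of a simplex is a familiar tool, see e.g.\ \cite{Ri}.

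The paper is organized as follows. In Section \ref{sec:relax} we reduce lower bounds for (Rel) to an extension problem and treat arbitrary dimensions. Section \ref{sec:planar} contains the deformation argument and the main results, Theorems \ref{thm:ext} and \ref{thm:main}. In Section \ref{sec:integer} we discuss fractional minimizers and the discrete problem, and in Section \ref{sec:gen} we collect some extensions and the questions that remain open.

\section{Relaxed Steiner problem and Lipschitz extensions}\label{sec:relax}

In this section $A=\{P_1,\dots,P_N\}$ is a set of $N\ge2$ distinct points of $\R^d$, with $d\geq 2$ arbitrary.

\subsection{The relaxed functional and its calibrations}

Following \cite[Section 4.2]{BoOrOu}, let
\[
K^0=\Big\{(q_1,\dots,q_{N-1})\in(\R^d)^{N-1}\,:\,\Big|\sum_{j\in J}q_j\Big|\le1\ \ \text{for all }J\subset\{1,\dots,N-1\}\Big\}.
\]
For $\R^d$-valued Radon measures $\Lambda=(\Lambda_1,\dots,\Lambda_{N-1})$ set
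\begin{equation}\label{eq:R0}
\mathcal R^0(\Lambda)=\sup\Big\{\sum_{i=1}^{N-1}\int_{\R^d}\phi_i\cdot d\Lambda_i\,:\,\phi\in C_c^\infty(\R^d;K^0)\Big\}.
\end{equation}
Let $L$ be a finite union of segments, oriented by a unit vector field $\tau$. Since $\sum_i(q_i\cdot\tau)^+\le1$ for $q\in K^0$, we have
\begin{equation}\label{eq:graphs}
\mathcal R^0(\Lambda)\le\int_L\max_ig_i\,d\H^1\qquad\text{if }\ \Lambda_i=g_i\tau\,\H^1\res L,\quad g_i\ge0.
\end{equation}
Sending a unit flow from each $P_i$ to $P_N$ along a Steiner minimal tree, we obtain
\begin{equation}\label{eq:trivial}
\Rel(A)\le\SMT(A)\le\MST(A).
\end{equation}

We endow $\R^N$ with the norm
\begin{equation}\label{eq:norm}
\|y\|=\max_{J\subset\{1,\dots,N\}}\Big|\sum_{j\in J}y_j\Big|.
\end{equation}
Distinct vectors $e_i$, $e_j$ of the canonical basis satisfy $\|e_i-e_j\|=1$. The next lemma is the calibration principle of \cite{MaMa,BoOrOu}, written in terms of potentials.

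\begin{lemma}[Calibrations]\label{lem:calib}
Let $z\colon\R^d\to(\R^N,\|\cdot\|)$ be bounded and $\lambda$-Lipschitz, with $\lambda>0$. Then
\[
\sum_{i=1}^{N-1}\big(z_i(P_i)-z_i(P_N)\big)\le\lambda\,\Rel(A).
\]
\end{lemma}

\begin{proof}
By mollification we may assume that $z$ is smooth. Let $\Lambda$ be a competitor for (Rel) with $\mathcal R^0(\Lambda)<\infty$, so that each $\Lambda_i$ has finite total variation. Let $\chi\in C^\infty_c(\R^d;[0,1])$ be equal to $1$ on $A$. The field $\phi$ with $\phi_i=-\lambda^{-1}\chi\nabla z_i$ takes values in $K^0$. Testing the divergence constraint with $\chi z_i$ gives
\[
z_i(P_i)-z_i(P_N)=\lambda\int\phi_i\cdot d\Lambda_i-\int z_i\nabla\chi\cdot d\Lambda_i.
\]
Sum over $i$ and let $\sup|\nabla\chi|\to0$.
\end{proof}

\subsection{Spanning trees and clusters}\label{sec:clusters}

Fix a minimal spanning tree $T$ of $A$ and let $H$ be the length of its longest edge. For $P,P'\in A$ let $U(P,P')$ be the length of the longest edge on the path of $T$ joining $P$ to $P'$, with $U(P,P)=0$. Then $U$ is an \emph{ultrametric}, that is, a distance satisfying $U(P,P'')\le\max\{U(P,P'),U(P',P'')\}$. Moreover
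\begin{equation}\label{eq:U}
U(P,P')\le|P-P'|,\qquad\text{with equality on the edges of }T,
\end{equation}
for otherwise an exchange of edges would shorten $T$.

For $t\ge0$, the classes of the equivalence relation $U(P,P')\le t$ are called the \emph{clusters} at level $t$. They are the vertex sets of the components of $T$ deprived of its edges longer than $t$. Hence their number $n(t)$ satisfies
\begin{equation}\label{eq:kruskal}
\int_0^H(n(t)-1)\,dt=\MST(A).
\end{equation}
Let $r(C)$ be the largest index of a terminal in the cluster $C$, and let $C_i(t)$ be the cluster of $P_i$ at level $t$. We define
\begin{equation}\label{eq:zeta}
c_i(t)=e_{r(C_i(t))},\qquad\zeta_i=\int_0^Hc_i(t)\,dt\in\R^N.
\end{equation}
Observe that $c_i(t)=c_j(t)$ whenever $t\ge U(P_i,P_j)$.

\begin{lemma}\label{lem:reduction}
If the map $P_i\mapsto\zeta_i$ has a bounded $\lambda$-Lipschitz extension $z\colon\R^d\to(\R^N,\|\cdot\|)$, then $\MST(A)\le\lambda\,\Rel(A)$.
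\end{lemma}

\begin{proof}
We have $\zeta_N=He_N$, so $z_i(P_N)=0$ for $i<N$. On the other hand $z_i(P_i)$ is the measure of the set of levels $t\in[0,H]$ with $r(C_i(t))=i$. At level $t$ there are exactly $n(t)-1$ indices $i<N$ with this property, one for each cluster not containing $P_N$. The claim follows from \eqref{eq:kruskal} and Lemma \ref{lem:calib}.
\end{proof}

\subsection{A bound valid in any dimension}

A first extension is obtained by surrounding the clusters with moats which overlap only slightly. It shows that the bound $1/\sqrt3$ of Graham and Hwang \cite{GrHw} for the Steiner ratio survives relaxation.

\begin{proposition}\label{prop:anyd}
For every $d$ and every finite $A\subset\R^d$, the map $P_i\mapsto\zeta_i$ has a bounded $\sqrt3$-Lipschitz extension to $\R^d$. In particular $\SMT(A)\le\MST(A)\le\sqrt3\,\Rel(A)$.
\end{proposition}

\begin{proof}
Any two clusters, of any levels, are nested or disjoint. Each cluster $C\ne A$ occurs for $t$ in an interval $[a_C,b_C)$. We have $b_C\le a_{C'}$ if $C\subsetneq C'\neq A$, and by \eqref{eq:U} the terminals outside $C$ are at distance at least $b_C$ from $C$. Set
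\[
f_C(x)=\big(b_C-\max\{a_C,\sqrt3\dist(x,C)\}\big)^+,\qquad z=\sum_{C\ne A}f_C\,e_{r(C)}.
\]
Then $f_C=b_C-a_C$ on $C$ and $f_C=0$ on $A\setminus C$, so that $z(P_i)=\zeta_i$.

Call $C$ active at $x$ if $a_C<\sqrt3\dist(x,C)<b_C$. For a.e.\ $x$ we have $\nabla f_C(x)=0$ if $C$ is not active, and $\nabla f_C(x)=\sqrt3\,u_C$ if it is, where $u_C$ is the unit vector pointing from $x$ to the nearest point of $C$.

Two distinct active clusters $C$, $C'$ are disjoint. Indeed $C\subsetneq C'$ would give $\sqrt3\dist(x,C')\le\sqrt3\dist(x,C)<b_C\le a_{C'}$. Let $P\in C$ and $P'\in C'$ be the nearest points, at distances $s\le s'$ from $x$. Then $|P-P'|\ge b_{C'}>\sqrt3\,s'$, whence
\[
u_C\cdot u_{C'}=\frac{s^2+s'^2-|P-P'|^2}{2ss'}\le\frac{s^2-2s'^2}{2ss'}\le-\frac12.
\]
A sum of $k$ of the vectors $u_C$ has therefore squared length at most $k-k(k-1)/2\le1$. Thus $|\sum_{j\in J}\nabla z_j|\le\sqrt3$ a.e.\ for every $J$, and we conclude by Lemma \ref{lem:reduction}.
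\end{proof}

\section{Sharp extension in the plane}\label{sec:planar}

This section is devoted to the optimal constant for $d=2$. Nothing is gained by restricting to the norm \eqref{eq:norm}, so we fix any finite-dimensional normed space $(X,\|\cdot\|)$ and a set $D\subset X$ of diameter at most $1$.

\subsection{Flat polygons and their fillings}

\begin{definition}
A \emph{flat polygon} is a closed disc $Q$, with $m\ge3$ marked boundary points $v_1,\dots,v_m$ in cyclic order, endowed with a length distance $d_Q$ which is locally isometric to the Euclidean plane at interior points, to a half-plane at unmarked boundary points, and to a Euclidean sector of some positive angle at each $v_j$. The points $v_j$ are the \emph{vertices} and the boundary segments between them are the \emph{sides}. A \emph{diagonal} is a straight segment which joins two vertices and otherwise lies in the interior of $Q$.
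\end{definition}

Angles equal to $\pi$ or larger than $2\pi$ are allowed, and $Q$ need not embed in the plane. Take any triangulation of an $m$-gon by diagonals, and any edge lengths satisfying the strict triangle inequalities. Gluing the corresponding Euclidean triangles produces a flat polygon, since there are no interior vertices. We recall two standard facts.

\begin{lemma}\label{lem:flat}
Let $Q$ be a flat polygon.
\begin{itemize}
\item[(i)] Each side or diagonal is the unique shortest path between its endpoints. Every shortest path between two vertices is a chain of sides and diagonals.
\item[(ii)] $Q$ has a Delaunay triangulation, i.e.\ a triangulation by diagonals in which the two angles opposite to each diagonal add up to at most $\pi$.
\end{itemize}
\end{lemma}

\begin{proof}
The space $Q$ is simply connected and locally CAT(0), hence CAT(0), so that locally shortest paths are the unique shortest paths between their endpoints \cite[II.1.4 and II.4.1]{BrHa}. A shortest path is straight away from the vertices, and if it touches a side at an interior point then it runs along that side. This proves (i).

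By the Gauss--Bonnet formula at least three vertices have angle less than $\pi$, and no shortest path passes through such a vertex. If $m=3$, then $Q$ is a Euclidean triangle. If $m\ge4$, there are two vertices such that both boundary arcs between them pass through a vertex with angle less than $\pi$. The shortest path joining them must then contain a diagonal. A diagonal splits $Q$ into two flat polygons with fewer vertices, so triangulations exist by induction. By (i) there are finitely many of them.

Choose one whose increasing list of angles is lexicographically largest. If the angles opposite to a diagonal added up to more than $\pi$, the two adjacent triangles would form a convex quadrilateral. Passing to the other diagonal of this quadrilateral would increase the smallest of the six angles involved \cite{La}, a contradiction.
\end{proof}

We now describe the boundary data. Let $(U_{jk})$ be an ultrametric on $\{1,\dots,m\}$, so that $U_{jk}>0$ for $j\neq k$, and let $H\ge\max U_{jk}$. Let $c_1,\dots,c_m\colon[0,H]\to D$ be step functions such that
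\begin{equation}\label{eq:merge}
c_j(t)=c_k(t)\qquad\text{for }t\ge U_{jk},
\end{equation}
and set $\zeta_j=\int_0^Hc_j$. For $j\ne k$ and $L=U_{jk}$ consider the path
\begin{equation}\label{eq:sigma}
\sigma_{jk}(s)=\int_s^Hc_j(t)\,dt+\int_{L-s}^Lc_k(t)\,dt,\qquad0\le s\le L.
\end{equation}
It is $1$-Lipschitz, because its derivative is a difference of two elements of $D$. By \eqref{eq:merge} it goes from $\zeta_j$ to $\zeta_k$ and satisfies
\begin{equation}\label{eq:symm}
\sigma_{kj}(L-s)=\sigma_{jk}(s).
\end{equation}

\begin{definition}
A flat polygon $Q$ with vertices $v_1,\dots,v_m$ is \emph{admissible} if $d_Q(v_j,v_k)\ge U_{jk}$ for all $j,k$, with equality when $v_j$ and $v_k$ are consecutive. A \emph{filling} of $Q$ is a Lipschitz map $z\colon Q\to X$ which coincides with $\sigma_{jk}$ on each side $[v_j,v_k]$, parametrized by arclength. We denote by $\lambda(Q)$ the least $\lambda\ge1$ such that $Q$ has a $\lambda$-Lipschitz filling.
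\end{definition}

Fillings exist: triangulate $Q$, interpolate linearly along the diagonals, and extend to each triangle by coning from its barycenter. The least constant is attained by the Ascoli--Arzel\`a theorem. We start by computing with triangles.

\begin{lemma}[Triangles]\label{lem:triangle}
If $m=3$ and $Q$ is admissible, then $\lambda(Q)\le2/\sqrt3$.
\end{lemma}

\begin{proof}
The two largest distances in an ultrametric triple are equal. So we may assume that $b=U_{12}\le L=U_{13}=U_{23}$, and that $Q$ is the triangle with vertices
\[
v_1=(-b/2,0),\qquad v_2=(b/2,0),\qquad v_3=(0,L\sin\theta),\qquad\cos\theta=\frac b{2L}\le\frac12.
\]
For $(x,y)\in Q$ put $w=y/\sin\theta\in[0,L]$. Where $w\le b$, let $p$ be the point of the interval $[w,b]$ closest to $x+(b+w)/2$, and let $q=b+w-p\in[w,b]$. Define
\[
z(x,y)=
\begin{cases}
\displaystyle\int_p^Hc_1+\int_q^bc_2+\int_{L-w}^Lc_3&\text{if }w\le b,\\[3mm]
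\displaystyle\int_w^Hc_1+\int_{L-w}^Lc_3&\text{if }w\ge b.
\end{cases}
\]
For $w=b$ we have $p=q=b$, so $z$ is continuous, and it is piecewise affine.

We check the boundary values. On $[v_1,v_2]$ we have $w=0$, $p=x+b/2$ and $q=b-p$, hence $z=\sigma_{12}(p)$. On $[v_1,v_3]$ the function $w$ is the arclength from $v_1$, and $x+(b+w)/2=w(\frac12+\cos\theta)\le w$. Thus $p=w$ and $q=b$ where $w\le b$, and $z=\sigma_{13}(w)$ on the whole side. On $[v_2,v_3]$ we have $x+(b+w)/2=b+w(\frac12-\cos\theta)\ge b$. Thus $p=b$ and $q=w$ where $w\le b$. Since $c_1=c_2$ on $[b,H]$, we get $z=\sigma_{23}(w)$ on the whole side.

Denote by a dot the derivative in a unit direction. Almost everywhere in $\{w<b\}$,
\[
\dot z=-\dot p\,c_1(p)-\dot q\,c_2(q)+\dot w\,c_3(L-w),
\]
and the three coefficients add up to zero. If $a_1+a_2+a_3=0$ and $y_1,y_2,y_3\in D$, then $\|\sum a_iy_i\|\le\max|a_i|$. Indeed we may assume $a_1a_2\ge0$, and then
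\[
\|a_1(y_1-y_3)+a_2(y_2-y_3)\|\le|a_1|+|a_2|=|a_3|.
\]
Hence $\|\dot z\|\le\max\{|\dot p|,|\dot q|,|\dot w|\}$ in $\{w<b\}$. Similarly $\|\dot z\|\le|\dot w|$ in $\{w>b\}$. Each of $\nabla p$, $\nabla q$ is a.e.\ equal to $0$, $\nabla w$ or $\nabla(w/2\pm x)$. Finally $\sin^2\theta\ge3/4$ gives
\[
|\nabla w|^2=\frac1{\sin^2\theta}\le\frac43,\qquad|\nabla(w/2\pm x)|^2=1+\frac1{4\sin^2\theta}\le\frac43.\qedhere
\]
\end{proof}

\subsection{Extremal polygons}

We keep $m$, $(U_{jk})$ and $c_1,\dots,c_m$ fixed and let the metric of the polygon vary. We write $|Q|$ for the area of $Q$.

\begin{proposition}[Compactness]\label{prop:comp}
Every sequence $\{Q_h\}_h$ of admissible polygons has a subsequence along which $\lambda(Q_h)\to\lambda(Q)$ and $|Q_h|\to|Q|$ for some admissible polygon $Q$.
\end{proposition}

\begin{proof}
\emph{Step 1.} All admissible polygons have the same perimeter $\ell$. Let $\eps=\min_{j\ne k}U_{jk}$, and consider a Delaunay triangulation of an admissible polygon. By Lemma \ref{lem:flat}(i) its edges have lengths in $[\eps,\ell]$. We claim that all its triangles have circumradius at most $\ell$.

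Suppose that the largest circumradius $R$ exceeds $\ell$. A triangle which is not obtuse has circumradius at most $1/\sqrt3$ times its longest edge, so all triangles of circumradius $R$ are obtuse. Among them choose one whose longest edge $e=[v_j,v_k]$ is as long as possible. Let $v_l$ be its third vertex and $\gamma>\pi/2$ the angle at $v_l$. Then
\[
|e|>\max\{d_Q(v_j,v_l),d_Q(v_l,v_k)\}\ge\max\{U_{jl},U_{lk}\}\ge U_{jk},
\]
so $e$ is not a side. In the other triangle adjacent to $e$, the angle opposite to $e$ is $\gamma'\le\pi-\gamma<\pi/2$. Its circumradius is $|e|/(2\sin\gamma')\ge|e|/(2\sin\gamma)=R$, hence equal to $R$. This triangle is therefore obtuse. As $\gamma'$ is acute, it has an edge longer than $e$, which contradicts our choice.

The claim is proved. It implies that every triangle has area at least $\eps^3/(4\ell)$.

\medskip
\emph{Step 2.} Along a subsequence, the Delaunay triangulations of the $Q_h$ have the same combinatorial type and their edge lengths converge. By Step 1 the limit lengths define nondegenerate triangles, which we glue to a flat polygon $Q$. The maps $Q_h\to Q$ which are affine on each triangle are isometric on each side, and their bi-Lipschitz constants tend to $1$. Hence $Q$ is admissible and $|Q_h|\to|Q|$. These maps carry fillings to fillings, so $\lambda(Q_h)\to\lambda(Q)$.
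\end{proof}

\begin{proposition}[Concavity]\label{prop:conc}
Let $m\ge4$ and let $Q$ be admissible. Assume that $d_Q(v_j,v_k)>U_{jk}$ for all pairs of distinct, nonconsecutive vertices. Then there exist admissible polygons $Q_+$, $Q_-$ such that
\begin{equation}\label{eq:conc}
\frac2{\lambda(Q)}\ge\frac1{\lambda(Q_+)}+\frac1{\lambda(Q_-)},\qquad2|Q|>|Q_+|+|Q_-|.
\end{equation}
\end{proposition}

\begin{proof}
Fix a triangulation of $Q$ and one of its diagonals $e$. For small $\delta>0$, let $Q_\pm$ be the flat polygon obtained by replacing $|e|^2$ with $|e|^2\pm\delta$ and keeping all other edge lengths. We identify $Q_\pm$ with $Q$ through the maps which are affine on each triangle. They are isometric on each side, and their bi-Lipschitz constants tend to $1$ as $\delta\to0$. Thus the strict inequalities between nonconsecutive vertices persist for small $\delta$. The equalities between consecutive vertices persist by Lemma \ref{lem:flat}(i). Hence $Q_\pm$ are admissible.

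In affine coordinates on a triangle, the metric is a quadratic form which depends linearly on the three squared edge lengths. Every tangent vector $\xi$ therefore satisfies $|\xi|_+^2+|\xi|_-^2=2|\xi|^2$, and so $|\xi|_++|\xi|_-\le2|\xi|$. Integrating along shortest paths of $Q$ we find
\[
d_{Q_+}+d_{Q_-}\le2d_Q.
\]
Let $\kappa_\pm=1/\lambda(Q_\pm)$ and let $z_\pm$ be optimal fillings of $Q_\pm$. They have the same boundary values, so $z=(\kappa_+z_++\kappa_-z_-)/(\kappa_++\kappa_-)$ is a filling of $Q$. It satisfies
\[
\|z(x)-z(x')\|\le\frac{d_{Q_+}(x,x')+d_{Q_-}(x,x')}{\kappa_++\kappa_-}\le\frac2{\kappa_++\kappa_-}\,d_Q(x,x').
\]
Since $2/(\kappa_++\kappa_-)\ge1$, this gives the first inequality in \eqref{eq:conc}.

The area of a triangle with edges $a,b,c$ is $\frac14\sqrt{4a^2b^2-(a^2+b^2-c^2)^2}$, which is a strictly concave function of $c^2$. Applying this to the two triangles adjacent to $e$ gives the second inequality.
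\end{proof}

\begin{proposition}[Filling inequality]\label{prop:fill}
Every admissible polygon $Q$ satisfies $\lambda(Q)\le2/\sqrt3$.
\end{proposition}

\begin{proof}
We argue by induction on $m$, for all choices of the data at once. The case $m=3$ is Lemma \ref{lem:triangle}. Let $m\ge4$ and assume that admissible polygons exist. By Proposition \ref{prop:comp}, $\lambda$ attains its maximum among them, and among the maximizers there is one of least area. It is enough to estimate $\lambda(Q)$ for this polygon $Q$.

Suppose that Proposition \ref{prop:conc} applied to $Q$. Since $\lambda(Q_\pm)\le\lambda(Q)$, the first inequality in \eqref{eq:conc} would force both $Q_+$ and $Q_-$ to be maximizers. By the second, one of them would have smaller area than $Q$, which is impossible. Hence there are two distinct, nonconsecutive vertices with $d_Q(v_j,v_k)=U_{jk}$.

The shortest path between them contains no other vertex $v_l$. Otherwise we would have
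\[
d_Q(v_j,v_k)\ge U_{jl}+U_{lk}>\max\{U_{jl},U_{lk}\}\ge U_{jk}.
\]
By Lemma \ref{lem:flat}(i) this path is a diagonal, of length $U_{jk}$. It splits $Q$ into two flat polygons with fewer vertices, each of which is admissible for the data restricted to its own vertices. By induction both have $2/\sqrt3$-Lipschitz fillings, and by \eqref{eq:symm} these agree along the diagonal. Since $d_Q$ is a length distance, together they form a $2/\sqrt3$-Lipschitz filling of $Q$.
\end{proof}

\begin{remark}{\rm
Let $Q$ be the unit square and $U_{jk}=1$ for $j\ne k$. Moving the squared length of a diagonal from $2$ to $1$ and to $3$ gives two rhombi, each made of two equilateral triangles. The resulting filling is the average of the fillings attached to the two triangulations of the square. Such averages are available because the problem is convex, and this is why the argument produces a calibration.}
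\end{remark}

\subsection{The planar estimate}

We return to a set of terminals $A\subset\R^2$, with $T$, $H$ and $U$ as in Section \ref{sec:clusters}.

\begin{theorem}[Extension]\label{thm:ext}
Let $A=\{P_1,\dots,P_N\}\subset\R^2$, and let $D$ be a set of diameter at most $1$ in a finite-dimensional normed space $X$. Let $c_1,\dots,c_N\colon[0,H]\to D$ be step functions with $c_i(t)=c_j(t)$ for $t\ge U(P_i,P_j)$. Then there exists a bounded $2/\sqrt3$-Lipschitz map $z\colon\R^2\to X$ such that $z(P_i)=\int_0^Hc_i$ for all $i$.
\end{theorem}

\begin{proof}
It suffices to define $z$ on the convex hull $K$ of $A$ and to compose with the nearest point projection onto $K$. If the terminals are collinear, then $K=T$, and the paths \eqref{eq:sigma} along the edges of $T$ define a $1$-Lipschitz map. Assume from now on that $K$ has nonempty interior.

Glue two copies of $K$ along their boundaries. We obtain a sphere $\Sigma$ which is flat except at the corners of $K$, and these are terminals. Draw $T$ on the first copy. The edges of a Euclidean minimal spanning tree meet only at common endpoints, so $T$ is an embedded tree containing all singular points of $\Sigma$. Cutting $\Sigma$ open along $T$ we get a flat polygon $Q$ with $m=2(N-1)$ sides, two for each edge of $T$. Each vertex $v_j$ of $Q$ lies over a terminal $P_{\pi(j)}$, and the natural map $Q\to\Sigma\to K$ is $1$-Lipschitz.

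Choose $\eps>0$ smaller than all distances between distinct vertices of $Q$, and set
\[
U_{jk}=\max\{U(P_{\pi(j)},P_{\pi(k)}),\eps\}\qquad\text{for }j\ne k.
\]
This is an ultrametric bounded by $H$, and the functions $c_{\pi(j)}$ satisfy \eqref{eq:merge}. By \eqref{eq:U} we have $d_Q(v_j,v_k)\ge U_{jk}$, with equality for consecutive vertices. So $Q$ is admissible, and by Proposition \ref{prop:fill} it has a $2/\sqrt3$-Lipschitz filling $z$.

By \eqref{eq:symm}, $z$ takes the same values on the two sides lying over an edge of $T$. It equals $\int_0^Hc_i$ at all vertices lying over $P_i$. Hence it descends to a continuous map on $\Sigma$, which we restrict to the first copy of $K$. Any segment in $K$ is a finite union of consecutive subsegments which lift isometrically to $Q$. Thus $z$ is $2/\sqrt3$-Lipschitz on $K$.
\end{proof}

Our main result follows at once.

\begin{theorem}\label{thm:main}
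For every finite set $A\subset\R^2$ with at least two points,
\[
\frac{\sqrt3}2\,\MST(A)\le\Rel(A)\le\SMT(A)\le\MST(A).
\]
The constant $\sqrt3/2$ is optimal. In particular $\SMT(A)\le\frac2{\sqrt3}\,\Rel(A)$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:ext} to $X=\R^N$ with the norm \eqref{eq:norm}, to $D=\{e_1,\dots,e_N\}$, and to the functions $c_i$ in \eqref{eq:zeta}. Lemma \ref{lem:reduction} gives the first inequality, and the others are \eqref{eq:trivial}. For the vertices of a unit equilateral triangle we have $\Rel(A)\le\SMT(A)=\sqrt3$ and $\MST(A)=2$.
\end{proof}

\section{Fractional minimizers and the discrete problem}\label{sec:integer}

\subsection{Minimizers with noninteger weights}

Theorem \ref{thm:main} can be used to solve (Rel) exactly in cases where no tree is a minimizer. The following configuration gives a short proof that the question in \cite[Remark 4.4]{BoOrOu} has a negative answer. It also shows that the equality cases of the relaxed inequality are not those of the inequality for trees.

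\begin{example}\label{ex:eight}{\rm
Identify $\R^2$ with $\mathbb C$, and let $\omega=e^{i\pi/3}$ and $h_k=\omega^k$. Let $A$ consist of the eight points $0,h_0,\dots,h_5$ and $P_8=h_0+h_5$, so that $\MST(A)=7$. We claim that
\[
\Rel(A)=\frac{7\sqrt3}2<\SMT(A).
\]

For $k=0,\dots,4$ let $Y_k$ be the tripod, of length $\sqrt3$, joining the vertices of the equilateral triangle $\{0,h_k,h_{k+1}\}$. Let $Y$ be the tripod of $\{h_0,h_5,P_8\}$. Orient $Y_0$ towards $h_0$, the tripods $Y_1,Y_2,Y_3$ towards $0$, $Y_4$ towards $h_5$, and $Y$ towards $P_8$. We first bring the unit mass of each terminal to $\{h_0,h_5\}$.
\begin{itemize}
\item The mass at $0$ is split evenly between $Y_0$ and $Y_4$.
\item The mass at $h_k$, for $k=2,3$, is split evenly between $Y_{k-1}$ and $Y_k$. It reaches $0$ and is then split between $Y_0$ and $Y_4$.
\item Half of the mass at $h_1$ follows $Y_0$. The other half follows $Y_1$ and then $Y_4$.
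\item Half of the mass at $h_4$ follows $Y_4$. The other half follows $Y_3$ and then $Y_0$.
\end{itemize}
From $h_0$ and $h_5$ all masses follow $Y$ to $P_8$. Each of the seven flows has density at most $1/2$ on every $Y_k$, and at most $1$ on $Y$. By \eqref{eq:graphs} we get $\Rel(A)\le\sqrt3\,(1+5/2)$, and equality holds by Theorem \ref{thm:main}.

Now cut a Steiner minimal tree of $A$ at the terminals, and consider one of the pieces. Its inner vertices are $120^\circ$ junctions, so its edges have directions $u\,\omega^k$ for a fixed unit complex number $u$. An edge from $x$ to $x'$ with direction $u_e$ has length $\overline{u_e}\,(x'-x)$. Summing over the edges, the contributions of the inner vertices cancel, and the length of the piece is $\bar u$ times an element of $\mathbb Z[\omega]$. It is therefore the square root of an integer. Hence $\SMT(A)$ is an algebraic integer, while $7\sqrt3/2$, whose square is $147/4$, is not. This proves the claim.

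A competitor with integer weights costs at least the length of the set which carries it, hence at least $\SMT(A)$. So no minimizer of (Rel) has integer weights.}
\end{example}

\subsection{The bidirected cut relaxation}

Let $V\subset\R^d$ be a finite set containing $A$, and consider the complete directed graph on $V$. In its flow formulation, the bidirected cut relaxation is the linear program
\[
\mathrm{BCR}(V,A)=\min\sum_{(v,v')}|v-v'|\,x_{vv'},
\]
where the capacities $x\ge0$ must allow, for each $i<N$ separately, a unit flow $0\le f^i\le x$ from $P_i$ to $P_N$.

\begin{corollary}
We have $\MST(A)\le\frac2{\sqrt3}\,\mathrm{BCR}(V,A)$ if $d=2$, and $\MST(A)\le\sqrt3\,\mathrm{BCR}(V,A)$ for every $d$. Hence the integrality gap of the bidirected cut relaxation is at most $2/\sqrt3$ on planar Euclidean instances and at most $\sqrt3$ on all Euclidean instances.
\end{corollary}

\begin{proof}
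Let $z$ be the extension of $P_i\mapsto\zeta_i$ given by Theorem \ref{thm:ext} or by Proposition \ref{prop:anyd}. For every feasible $x$, the identity in the proof of Lemma \ref{lem:reduction} gives
\[
\MST(A)=\sum_{i<N}\sum_{(v,v')}f^i_{vv'}\big(z_i(v)-z_i(v')\big)\le\sum_{(v,v')}x_{vv'}\,\|z(v)-z(v')\|.
\]
We conclude by the Lipschitz bound on $z$, since $T$ is an integral solution.
\end{proof}

\section{Generalizations}\label{sec:gen}

Theorem \ref{thm:ext} applies to targets other than the norm \eqref{eq:norm}. Let the points of a finite set $A\subset\R^2$ be at mutual distance at least $1$, and let $f$ map $A$ onto a set of diameter at most $1$ in any normed space. We may work in the span of $f(A)$ and take $c_i=f(P_i)$ on $[0,1)$ and $c_i=f(P_N)$ on $[1,H]$. After a translation we obtain a $2/\sqrt3$-Lipschitz extension of $f$ to the plane. By Lemma \ref{lem:calib} this constant cannot be improved, already for an equilateral triangle.

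\medskip\noindent
The anisotropic problems proposed in \cite[Section 6]{BoOrOu} are also covered, with a larger constant. Let $|\cdot|_a$ be a norm on $\R^2$, and define $\Rel_a$ by using the dual norm in $K^0$. By John's theorem we may assume $|x|\le|x|_a\le\sqrt2\,|x|$ after a linear change of variables. Then
\[
\Rel_a(A)\ge\Rel(A)\ge\frac{\sqrt3}2\,\MST(A)\ge\sqrt{\frac38}\;\MST_a(A).
\]
The gap is thus at most $\sqrt{8/3}<1.633$ in every normed plane, including the rectilinear one.

\medskip\noindent
Some questions are not settled here. Theorem \ref{thm:main} is sharp as a comparison between $\Rel$ and $\MST$. For the supremum of $\SMT/\Rel$ in the plane, it shows together with Example \ref{ex:eight} only that the value lies in $(1,2/\sqrt3\,]$. We do not claim that the constant $\sqrt3$ is optimal for $d\ge3$, where the cutting argument of Section \ref{sec:planar} is not available. Finally, for the Gilbert--Steiner problem with exponent $\alpha>0$, the constraint set $K^\alpha$ of \cite{BoOrOu} contains $K^0$, and a minimal spanning tree costs at most $(N-1)^\alpha\,\MST(A)$. This bounds the planar gap by $\frac2{\sqrt3}(N-1)^\alpha$, but our method does not give a sharp estimate in that case.

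\end{document}
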